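\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\operatorname{vol}}

\title[Martin compactification with unbounded negative curvature]{Martin compactification of Cartan-Hadamard manifolds with unbounded negative curvature}
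\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{31C35, 31C12, 53C21, 58J65}

\begin{document}

\begin{abstract}
We determine how fast the curvature of a Cartan-Hadamard manifold $M^n$ with $K_M\leq -1$ may tend to $-\infty$ before the theorem of Anderson and Schoen fails. If $\Ric\geq-\eps_n(\log r/\log\log r)^2$ near infinity, then the Martin compactification associated with $\Delta-\lambda$ is the geometric compactification for every $\lambda\geq0$. In each dimension $n\geq3$ this is false when $\eps_n$ is replaced by a large constant. In each dimension $n\geq4$ we also construct a manifold with $-C\log^2r\leq K_M\leq-1$ near infinity on which the Dirichlet problem at infinity is solvable, while the Poisson formula and the Fatou theorem for bounded harmonic functions both fail.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the Martin compactification of a Cartan-Hadamard manifold whose sectional curvature is at most $-1$ but has no lower bound. We find the order of growth of the curvature at which the Martin boundary ceases to be the sphere at infinity. We also show that the Poisson formula for bounded harmonic functions breaks down at almost the same order.

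Positive harmonic functions on the disk correspond to measures on the circle, by the formula of G. Herglotz \cite{He}. R. Martin \cite{Ma} discovered that such a correspondence persists in great generality, once the circle is replaced by the set of limits of normalized Green's functions. To use his formula on a given space, one has to identify this set.

A Cartan-Hadamard manifold $M$ comes with an obvious candidate, the boundary $S_\infty(M)$ of its geometric compactification $\tilde M$, see \cite{EO}. Suppose that the sectional curvature is pinched, $-b^2\leq K_M\leq-1$. M. Anderson \cite{And} and D. Sullivan \cite{Su} solved the Dirichlet problem with data on $S_\infty(M)$, and Anderson and R. Schoen \cite{AS} proved that $\tilde M$ is the Martin compactification. A. Ancona \cite{An1} obtained the same conclusion for a class of operators that contains $\Delta-\lambda$, $\lambda\geq0$. Pinching is not a necessary condition. H.-D. Cao and C. He \cite{CH} computed the Martin compactification for $\Delta-1$ of an unpinched surface arising from steady Ricci solitons, and found it to be geometric. Results for the Laplace operator on unpinched surfaces are due to R. Neel \cite{Ne}.

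It is therefore natural to ask how far the pinching can be relaxed in higher dimensions. Some lower bound on the curvature is needed, in view of the examples of Ancona \cite{An2} and A. Borb\'ely \cite{Bo2}. For the Dirichlet problem an exponential bound is enough. This was shown by Borb\'ely \cite{Bo1}, and E. P. Hsu \cite{Hs} reached the condition $-Ce^{(2-\eta)r}\leq K_M\leq-1$ with $\eta>0$. Here and below $r$ is the distance to a fixed point $o\in M$. Our first two results answer the question for the Martin boundary, where the critical growth turns out to be far slower. We write $\hat M$ for the Martin compactification associated with $\calL=\Delta-\lambda$.

\begin{thm}\label{thm:main}
For each $n\geq2$ there is a constant $\eps_n>0$ with the following property. Let $M^n$ be a Cartan-Hadamard manifold with $K_M\leq-1$ and
\begin{equation}\label{eqn:mainRic}
\Ric\geq-\eps_n\left(\frac{\log r}{\log\log r}\right)^2\quad\text{outside a compact set}.
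\end{equation}
Then for every $\lambda\geq0$ the identity map of $M$ extends to a homeomorphism from $\hat M$ onto $\tilde M$, and all points of the Martin boundary are minimal.
\end{thm}

\begin{thm}\label{thm:sharp}
For each $n\geq3$ there are a Cartan-Hadamard manifold $M^n$ with $K_M\leq-1$ and
\[
K_M\geq-2000\left(\frac{\log r}{\log\log r}\right)^2\quad\text{outside a compact set},
\]
and a point $\xi\in S_\infty(M)$, such that for every $\lambda\geq0$ uncountably many minimal points of the Martin boundary are limits of sequences converging to $\xi$.
\end{thm}

\begin{remark}
\begin{enumerate}[(a)]
\item Thus curvature of order $o\big((\log r/\log\log r)^2\big)$ is always allowed in the Anderson-Schoen theorem, and $o$ cannot be replaced by $O$. We do not determine the best value of $\eps_n$.
\item R. Ji \cite[Theorem 1.4]{Ji} stated that the two boundaries are naturally homeomorphic for $\lambda=0$ whenever $-Ce^{(2/3-\eta)r}\leq K_M\leq-1$. Theorem \ref{thm:sharp} is a counterexample to that statement. The boundary Harnack inequalities of \cite{Ji} concern cones with vertex at the base point, and we do not contradict them. Uniqueness of the kernel function at $\xi$ requires such inequalities at vertices tending to $\xi$, and their constants deteriorate along the way.
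\end{enumerate}
\end{remark}

One half of the identification does survive under exponential growth. For $\lambda=0$ and the exponent $2/3$ in place of $2$, the following result is contained in \cite{Ji}.

\begin{thm}\label{thm:surjection}
Let $M^n$ be a Cartan-Hadamard manifold with $K_M\leq-1$ and $\Ric\geq-Ce^{(2-\eta)r}$ for some $C,\eta>0$. Then for every $\lambda\geq0$ the identity map of $M$ extends to a continuous surjection $\Pi:\hat M\to\tilde M$.
\end{thm}

One may hope that $\Pi$ is at least injective almost everywhere, so that $S_\infty(M)$ still accounts for all bounded harmonic functions. Under Hsu's condition, Brownian motion started at $q\in M$ converges to a point of $S_\infty(M)$. The law $\nu_q$ of the limit is the harmonic measure, and the Poisson integral
\begin{equation}\label{eqn:Poisson}
u(q)=\int_{S_\infty(M)}\varphi\,d\nu_q
\end{equation}
solves the Dirichlet problem for continuous $\varphi$, see \cite{Hs}. When the Martin and geometric compactifications agree, as in Theorem \ref{thm:main}, every bounded harmonic function is the Poisson integral of a bounded Borel function. In pinched curvature it also has non-tangential limits almost everywhere \cite{AS}. A non-tangential limit at $\xi$ is a common limit along all sequences that tend to $\xi$ within bounded distance of a geodesic ray. Both properties are lost slightly above the threshold (\ref{eqn:mainRic}).

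\begin{thm}\label{thm:Poisson}
For each $n\geq4$ there are a Cartan-Hadamard manifold $M^n$, with $K_M\leq-1$ everywhere and $K_M\geq-C\log^2r$ outside a compact set, and a bounded harmonic function $u$ on $M$, such that
\begin{enumerate}
\item $u$ is not of the form (\ref{eqn:Poisson}) for any bounded Borel function $\varphi$;
\item at each point of a set of positive harmonic measure, $u$ has no non-tangential limit.
\end{enumerate}
\end{thm}

\begin{remark}
\begin{enumerate}[(a)]
\item Bounded harmonic functions that are not Poisson integrals were studied by Arnaudon-Thalmaier-Ulsamer \cite{ATU} on manifolds of Ancona-Borb\'ely type, where the Dirichlet problem at infinity is not solvable. On the manifolds of Theorems \ref{thm:sharp} and \ref{thm:Poisson} it is solvable, by \cite{Hs}.
\item For $n\geq4$, the bounds $-C(\log r)^\alpha\leq K_M\leq-1$ near infinity imply the Poisson formula exactly when $\alpha<2$. A factor $(\log\log r)^2$ remains between Theorems \ref{thm:main} and \ref{thm:Poisson}, and we do not know whether Theorem \ref{thm:Poisson} holds for $n=3$.
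\end{enumerate}
\end{remark}

\smallskip

Let us describe the proofs. The main tool is a boundary Harnack inequality whose constant is $\exp(Cb\log b)$ where the curvature is of size $b^2$, see Theorem \ref{thm:BHP}. We obtain it from a weighted $L^2$ estimate in the spirit of S. Agmon \cite{Ag}. The underlying fact, that paths far from a geodesic contribute very little to the Green's function, is also behind the pre-Ancona inequalities of Gou\"ezel \cite{Go} and Ledrappier-Lim \cite{LL}. Theorems \ref{thm:main} and \ref{thm:surjection} are deduced in Section 4.

Our examples are warped products over a hyperbolic base, like those of \cite{An2,Bo2}. In Section 5 we surround a geodesic with a very negatively curved tube of radius $\frac18\log b$. The heuristic is that Brownian motion conditioned to follow the geodesic travels outside the tube, where its angle around the geodesic hardly changes. In Section 6 two oscillating warping functions produce a drift that traps unconditioned Brownian motion in either of two channels leading to the same boundary points.

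\medskip

\section{Preliminaries}

In this section we fix the notation and record the standard facts that will be used. In Sections 2--4, $M^n$ is a Cartan-Hadamard manifold with $K_M\leq-1$, and $\calL=\Delta-\lambda$ with $\lambda\geq0$.

\subsection{The Martin compactification}
Let $G_U$ be the minimal Green's function of $\calL$ on a domain $U$, and let $G=G_M$. The Martin kernel is $K(x,y)=G(x,y)/G(o,y)$. The space $\hat M$ is a metrizable compactification of $M$. A divergent sequence $y_j\in M$ converges in $\hat M$ exactly when $K(\cdot,y_j)$ converges locally uniformly, and a boundary point $\omega$ is determined by the limit function $K(\cdot,\omega)$. A positive $\calL$-harmonic function $h$ is \emph{minimal} if the only $\calL$-harmonic functions between $0$ and $h$ are multiples of $h$. The point $\omega$ is called minimal if $K(\cdot,\omega)$ is. We use Martin's theorem in the following form, see \cite{Ma} and \cite[Section 6]{Ta}.

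\begin{thm}\label{thm:Martinrep}
Every positive $\calL$-harmonic function on $M$ equals $\int K(\cdot,\omega)\,d\nu(\omega)$ for a finite Borel measure $\nu$ carried by the minimal points of $\hat M\setminus M$.
\end{thm}

\subsection{Estimates for $\calL$-harmonic functions}

\begin{proposition}\label{prop:standard}
The following hold with a constant $C=C(n)$.
\begin{enumerate}[(i)]
\item $\int\abs{\nabla f}^2\geq\frac14\int f^2$ for every Lipschitz function $f$ with compact support.
\item If $\Ric\geq-(n-1)b^2$ on $B(x,1)$ with $b\geq1$, and $w>0$ is $\calL$-harmonic on this ball, then $\abs{\nabla\log w}(x)\leq C(b+\sqrt\lambda)$.
\item If $\Ric\geq-(n-1)b^2$ on $B(x,R)$ with $b\geq1$, then $\vol B(x,R)\leq Ce^{(n-1)bR}$.
\item $G(x,y)\leq C$ when $d(x,y)\geq1$, and $G(\cdot,y)$ is square integrable outside every ball centered at $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from McKean's inequality \cite{Mc}, and (iii) from Bishop's volume comparison. Part (ii) is the gradient estimate of Cheng-Yau \cite{CY} for the harmonic function $w(x)\cos(\sqrt\lambda\,\tau)$ on a ball of radius $(1+\sqrt\lambda)^{-1}$ in $M\times\Real$. The bound in (iv) comes from comparison with the Green's function of $\Delta$ on $\Hyp^n$. By (i), $G$ is the kernel of a bounded operator on $L^2(M)$. By the local Harnack inequality, $G(\cdot,y)$ is at most a constant multiple of $\int_{B(y,\delta)}G(\cdot,z)\,dz$ outside $B(y,2\delta)$. This proves (iv).
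\end{proof}

We refer to (ii), integrated along a path, as the Harnack inequality. It does not use the upper bound on the curvature.

\begin{lemma}\label{lem:Cacc}
Let $\phi$ be a bounded Lipschitz function on $M$. Let $w$ be $\calL$-harmonic near the support of $\phi$ and square integrable on this support. Then
\[
\max\set{\frac14\int\phi^2w^2,\ \int\abs{\nabla(\phi w)}^2}\leq\int\abs{\nabla\phi}^2w^2.
\]
In particular, an $\calL$-harmonic function in $L^2(M)$ is zero.
\end{lemma}

\begin{proof}
If $\phi$ has compact support, integration by parts gives
\[
\int\abs{\nabla(\phi w)}^2+\lambda\int\phi^2w^2=\int\abs{\nabla\phi}^2w^2,
\]
and we apply Proposition \ref{prop:standard}(i). In general, take $\eta_R\in C_c^\infty(M)$ with $0\leq\eta_R\leq1$, $\eta_R=1$ on $B(o,R)$ and $\abs{\nabla\eta_R}\leq1/R$. Replace $\phi$ by $\phi\eta_R$ and let $R\to\infty$. The last statement is the case $\phi=1$.
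\end{proof}

\subsection{Half-spaces and the geometric boundary}
Given $\xi\in S_\infty(M)$, let $\gamma:\Real\to M$ be the unit speed geodesic with $\gamma(0)=o$ and $\gamma(\infty)=\xi$. Let $\gamma(s(x))$ be the point of $\gamma$ nearest to $x$, and let $\rho(x)$ be the distance from $x$ to $\gamma$. The normal exponential map of $\gamma$ is a diffeomorphism. Hence $s$ is smooth and the half-spaces
\[
U_t=U_t(\xi)=\set{x\in M:s(x)<t}
\]
are connected.

\begin{lemma}\label{lem:halfspace}
\begin{enumerate}[(i)]
\item $\abs{\nabla s}\leq1/\cosh\rho$.
\item For each $t$, the point $\xi$ has a neighborhood $O\subset\tilde M$ with $s>t$ on $O\cap M$.
\item If $\xi'\neq\xi$, then $U_t(\xi)\cup U_t(\xi')=M$ for all large $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
A variation of geodesics normal to $\gamma$ gives a Jacobi field $J$ with $J(0)$ tangent and $J'(0)$ normal to $\gamma$. Since $K_M\leq-1$, we have $\abs{J(\rho)}\geq\abs{J(0)}\cosh\rho$, which is (i). The function $d(x,\gamma(\cdot))$ is convex. So $s(x)>t$ exactly when $x\neq\gamma(t)$ and the angle at $\gamma(t)$ between $x$ and $\xi$ is less than $\pi/2$. This gives (ii). If $s(x)\geq t>0$ and $x\notin\gamma$, the triangle $o,\gamma(t),x$ has an angle at least $\pi/2$ at $\gamma(t)$. Its comparison triangle in $\Hyp^2$ has larger angles. Hence the angle at $o$ between $x$ and $\xi$ is at most $\arcsin(1/\cosh t)$, and (iii) follows.
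\end{proof}

\medskip

\section{A boundary Harnack inequality with explicit constant}

In this section we compare positive $\calL$-harmonic functions on a half-space, see Theorem \ref{thm:BHP}. Square integrability takes the place of the usual assumption that the functions vanish at infinity.

\smallskip

Fix an integer $N\geq1$ and put $\theta=N/(N+1)$. We assume that
\begin{equation}\label{eqn:b}
\Ric\geq-(n-1)b(r)^2,\qquad b(r)=O(e^{\beta r})\ \text{ for some }\beta<\theta,
\end{equation}
where $b$ is non-decreasing and $b\geq1+\sqrt\lambda$. The positive constants $C,c$ in this section depend only on $n$ and $N$. For $t\geq0$ let
\begin{equation}\label{eqn:A}
A(t)=C\sum_{j=1}^\infty\exp\left(Cj\,b(t+j+4)-ce^{\theta j}\right),
\end{equation}
with $C$ sufficiently large and $c$ sufficiently small. The series converges by (\ref{eqn:b}).

\begin{thm}\label{thm:BHP}
Let $\xi\in S_\infty(M)$, $t\geq0$, $z=\gamma(t)$ and $U=U_{t+4}$. If $u>0$ is $\calL$-harmonic and square integrable on $U$, then
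\begin{equation}\label{eqn:BHP}
A(t)^{-1}G_U(x,z)\leq\frac{u(x)}{u(z)}\leq A(t)\,G_U(x,z)\qquad\text{for all }x\in U_{t-5}.
\end{equation}
\end{thm}

The proof rests on the following estimate of Carleson type.

\begin{lemma}\label{lem:Carleson}
If $w>0$ is $\calL$-harmonic and square integrable on $\set{\abs{s-t}<4}$, then
\[
\int_{\abs{s-t}<1}\left(w^2+\abs{\nabla w}^2\right)\leq A(t)\,w(z)^2.
\]
\end{lemma}

\begin{proof}
Let $\delta=3-\abs{s-t}$. Put $\phi=\exp(-\delta^{-N})$ where $\delta>0$, and $\phi=0$ elsewhere. By Lemma \ref{lem:halfspace}(i),
\[
\abs{\nabla\phi}\leq\frac{N\delta^{-N-1}}{\cosh\rho}\,\phi\qquad\text{where }\delta>0.
\]
At a point where $\abs{\nabla\phi}^2>\phi^2/8$ we thus have $\delta^{-N-1}\geq ce^\rho$, hence $\delta^{-N}\geq ce^{\theta\rho}$ and
\[
\abs{\nabla\phi}^2\leq N^2\delta^{-2N-2}\exp(-2\delta^{-N})\leq C\exp(-\delta^{-N})\leq C\exp(-ce^{\theta\rho}).
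\]
So $\abs{\nabla\phi}^2\leq\phi^2/8+C\exp(-ce^{\theta\rho})$ almost everywhere. We insert this in Lemma \ref{lem:Cacc} and absorb the first term, which gives
\begin{equation}\label{eqn:Agmon}
\int\phi^2w^2\leq C\int_{\abs{s-t}<3}\exp(-ce^{\theta\rho})\,w^2.
\end{equation}

For $j\geq1$ let $E_j=\set{\abs{s-t}<3,\ j-1\leq\rho<j}$. A point of $E_j$ is joined to $z$ by a path of length at most $j+3$, consisting of a normal geodesic and a segment of $\gamma$. The unit balls centered on this path lie in $\set{\abs{s-t}<4}$ and in $B(o,t+j+4)$. By Proposition \ref{prop:standard}(ii) and (iii),
\[
\int_{E_j}w^2\leq C\exp\big(Cj\,b(t+j+4)\big)\,w(z)^2.
\]
Since $\phi\geq1/e$ on $\set{\abs{s-t}\leq2}$, inequality (\ref{eqn:Agmon}) bounds the integral of $w^2$ over this set by $w(z)^2$ times a series of the form (\ref{eqn:A}). To bound the gradient, apply Lemma \ref{lem:Cacc} to a cut-off function of $s$ that equals $1$ for $\abs{s-t}\leq1$ and vanishes for $\abs{s-t}\geq2$.
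\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BHP}]
On $\pd B(z,1)$ we have $u\geq e^{-Cb(t+2)}u(z)$ and $G_U(\cdot,z)\leq C$. The maximum principle on an exhaustion of $U$ gives
\[
u(z)\,G_U(\cdot,z)\leq Ce^{Cb(t+2)}u\qquad\text{on }U\setminus B(z,1).
\]
The constant is dominated by the first term of (\ref{eqn:A}), so the lower bound holds.

For the upper bound fix $x\in U_{t-5}$ and let $w=G_U(x,\cdot)$. If $\phi\in C_c^\infty(U)$ equals $1$ near $x$, then
\[
u(x)=-\int w\,\calL(\phi u)=\int\langle\nabla\phi,\ u\nabla w-w\nabla u\rangle.
\]
Take $\phi=\chi(s)\eta_R$. Here $\eta_R$ is as in Lemma \ref{lem:Cacc}, and $\chi$ is a smooth function that decreases from $1$ to $0$ on $[t-1,t+1]$ with $\abs{\chi'}\leq1$. By Proposition \ref{prop:standard}(iv) and Lemma \ref{lem:Cacc}, the functions $u,w$ and their gradients are square integrable on $U_{t+2}\setminus B(x,1)$. Letting $R\to\infty$, we obtain
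\[
u(x)\leq\int_{\abs{s-t}<1}\big(u\abs{\nabla w}+w\abs{\nabla u}\big).
\]
Lemma \ref{lem:Carleson} applies to both $u$ and $w$. By the Cauchy-Schwarz inequality, the right hand side is at most $A(t)u(z)w(z)$.
\end{proof}

\medskip

\section{From the Martin boundary to the geometric boundary}

In this section we construct the map $\Pi$ and describe its fibers, see Theorem \ref{thm:fibers}. Theorems \ref{thm:surjection} and \ref{thm:main} are proved afterwards.

\begin{definition}
For $\xi\in S_\infty(M)$, let $\calP_\xi$ be the set of positive $\calL$-harmonic functions on $M$ that are square integrable on $U_t(\xi)$ for every $t$.
\end{definition}

By Lemmas \ref{lem:Cacc} and \ref{lem:halfspace}(iii), the sets $\calP_\xi$ are pairwise disjoint.

\begin{thm}\label{thm:fibers}
Assume (\ref{eqn:b}). Then the identity map of $M$ extends to a continuous surjection $\Pi:\hat M\to\tilde M$, and for every $\xi\in S_\infty(M)$:
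\begin{enumerate}
\item $K(\cdot,\omega)\in\calP_\xi$ for all $\omega\in\Pi^{-1}(\xi)$;
\item $\Pi^{-1}(\xi)$ contains a minimal point.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $\xi$ and $t\geq6$, so that $o\in U_{t-5}$. If $s(y)\geq t+5$, then Theorem \ref{thm:BHP} applies to $G(\cdot,y)$ and yields
\begin{equation}\label{eqn:Kbound}
K(x,y)\leq A(t)^2\,\frac{G_U(x,z)}{G_U(o,z)}\qquad\text{for }x\in U_{t-5}.
\end{equation}
The right hand side is independent of $y$ and square integrable on $U_{t-5}$. By Lemma \ref{lem:halfspace}(ii), every limit of kernels $K(\cdot,y_j)$ with $y_j\to\xi$ therefore belongs to $\calP_\xi$.

Let $y_j\in M$ converge to $\omega\in\hat M\setminus M$. Then $K(\cdot,\omega)\in\calP_\xi$ for each accumulation point $\xi$ of $y_j$ in $\tilde M$. As the sets $\calP_\xi$ are disjoint, $y_j$ converges in $\tilde M$ to a point $\Pi(\omega)$ that depends only on $\omega$. A diagonal argument shows that $\Pi$ is continuous. Its image is compact and contains $M$, so $\Pi$ is onto. We have also proved (1).

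For (2), take $u\in\calP_\xi$ and let $\nu$ be its measure in Theorem \ref{thm:Martinrep}. It is enough to show that $\nu$ is carried by $\Pi^{-1}(\xi)$. Given $\xi'\neq\xi$, choose $t\geq6$ with $U_{t-5}(\xi)\cup U_{t-5}(\xi')=M$. We apply (\ref{eqn:Kbound}) and Lemma \ref{lem:halfspace}(ii) at $\xi'$. They give an open neighborhood $O$ of $\xi'$ such that all kernels $K(\cdot,\omega)$ with $\Pi(\omega)\in O$ are bounded on $U_{t-5}(\xi')$ by a single square integrable function. Hence
\[
u'=\int_{\Pi^{-1}(O)}K(\cdot,\omega)\,d\nu(\omega)
\]
is square integrable on $U_{t-5}(\xi')$. It is also square integrable on $U_{t-5}(\xi)$, because $u'\leq u$. By Lemma \ref{lem:Cacc}, $\nu(\Pi^{-1}(O))=u'(o)=0$. Countably many such sets $O$ cover $S_\infty(M)\setminus\set{\xi}$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surjection}]
We may assume $\eta<2$. Then (\ref{eqn:b}) holds with $\beta=1-\eta/2$ and $N$ large, and Theorem \ref{thm:fibers} applies.
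\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\eps_n\leq1$. Condition (\ref{eqn:b}) holds with $N=1$ and a function $b$ that equals $\sqrt{\eps_n}\log r/\log\log r$ for large $r$.

\begin{claim}
If $\eps_n$ is small enough, then $A(t)\leq t^{1/4}$ for all large $t$.
\end{claim}

For large $t$ and all $j\geq1$ we have $b(t+j+4)\leq b(t)+j$. The terms of (\ref{eqn:A}) with $j\leq8\log b(t)$ therefore add up to at most $\exp(Cb(t)\log b(t))$. In the other terms $b(t)\leq e^{j/8}$, so their sum is at most
\[
C\sum_{j=1}^\infty\exp\left(Cj(e^{j/8}+j)-ce^{j/2}\right)<\infty.
\]
Since $b(t)\log b(t)\leq\sqrt{\eps_n}\log t$, we get $A(t)\leq t^{C\sqrt{\eps_n}}$ for large $t$, where $C$ depends only on $n$. This proves the claim.

Let $u,v\in\calP_\xi$ with $u(o)=v(o)=1$. We show that $u=v$ by the usual reduction of oscillation. Let $D(t)$ be the oscillation of $u/v$ on $U_{t-5}$. Applying (\ref{eqn:BHP}) to $u$ and $v$, both at $x$ and at $o$, we find for large $t$ that
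\begin{equation}\label{eqn:apriori}
D(t)\leq\sup_{U_{t-5}}\frac uv\leq A(t)^4\leq t.
\end{equation}
Let $m_-$ and $m_+$ be the infimum and the supremum of $u/v$ on $U_{t+4}$, and let $m_0$ be its value at $\gamma(t)$. Each of $u-m_-v$ and $m_+v-u$ is either positive or identically zero on $U_{t+4}$. Comparing them with $v$ by (\ref{eqn:BHP}), we obtain on $U_{t-5}$
\[
\frac uv-m_-\geq A(t)^{-2}(m_0-m_-),\qquad m_+-\frac uv\geq A(t)^{-2}(m_+-m_0).
\]
Thus $D(t)\leq(1-t^{-1/2})D(t+9)$ for large $t$. Together with (\ref{eqn:apriori}), this gives
\[
D(t)\leq(t+9k)\prod_{i=0}^{k-1}\left(1-(t+9i)^{-1/2}\right)\longrightarrow0\qquad\text{as }k\to\infty.
\]
Hence $u=v$.

By Theorem \ref{thm:fibers}(1), the map $\Pi$ is injective, so it is a homeomorphism. A positive $\calL$-harmonic function that lies below an element of $\calP_\xi$ belongs to $\calP_\xi$, and is therefore proportional to that element. So every boundary point is minimal.
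\end{proof}

\medskip

\section{A boundary point with many Martin kernels}

In this section we prove Theorem \ref{thm:sharp}. We construct a metric that is invariant under rotations about a geodesic, and we show that no invariant function is minimal, see Theorem \ref{thm:nonminimal}.

\subsection{The metric}
Let $m=n-2\geq1$. On $M=\Real\times\Real^{n-1}$ we use the coordinate $s\in\Real$ and polar coordinates $(\rho,\vartheta)\in[0,\infty)\times\sph^m$. The base point $o$ is the origin. For a large constant $s_0$ put
\[
\tau=\sqrt{s_0^2+s^2},\qquad b(s)=\frac{20\log\tau}{\log\log\tau},\qquad R(s)=\frac18\log b(s).
\]
We take $s_0$ so large that $R\geq3$. Fix a smooth function $\ell$ with $\ell=0$ on $(-\infty,0]$, $\ell=1$ on $[2,\infty)$ and $0\leq\ell'\leq1$. Define
\[
k=\left(\frac{\coth\rho}{b(s)}+\ell\big(\rho-R(s)\big)\right)^{-1},\qquad\psi=\int_0^\rho k\,d\rho,\qquad F=e^\psi\sinh\rho,
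\]
and
\begin{equation}\label{eqn:metric1}
g=d\rho^2+\cosh^2\rho\,ds^2+F(s,\rho)^2\,g_{\sph^m}.
\end{equation}
For $\rho\leq R(s)$ we have $F=\sinh\rho\,(\cosh\rho)^{b(s)}$, so $g$ is smooth across the axis $\set{\rho=0}$. The axis is a geodesic. Since $F\geq\sinh\rho$, the metric $g$ dominates the hyperbolic metric and is complete.

\begin{proposition}\label{prop:curv1}
If $s_0$ is large, then $-2b(s)^2\leq K_M\leq-\frac12$ everywhere, and $K_M\geq-10$ on $\set{\rho\geq R(s)+2}$.
\end{proposition}

\begin{proof}
We have $0\leq k\leq b\tanh\rho$ and $k_\rho=k^2\big((b\sinh^2\rho)^{-1}-\ell'\big)$, so
\begin{equation}\label{eqn:krho}
-k^2\leq k_\rho\leq b,\qquad0\leq\psi\leq b\rho^2/2.
\end{equation}
The first two derivatives of $1/k$ with respect to $\log b$ are bounded by $1/k+C\leq Cb/k$. The first two derivatives of $\log b$ with respect to $s$ are $O(1/\tau)$. Hence $\abs{k_s}+\abs{k_{ss}}\leq Cb^3/\tau$, and for large $s_0$
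\begin{equation}\label{eqn:slow}
\abs{k_s}+\abs{k_{ss}}\leq\frac1{10b},\qquad\abs{\psi_s}+\abs{\psi_{ss}}\leq\frac\rho{10b}.
\end{equation}

The metric is a warped product over a hyperbolic half-plane. So the eigenvalues of its curvature operator are $-1$, the eigenvalues of $-\nabla^2F/F$, and, if $m\geq2$, the number $(1-\abs{\nabla F}^2)/F^2$. In the orthonormal frame $\pd_\rho$, $\pd_s/\cosh\rho$ of the half-plane,
\begin{align*}
(\nabla^2F)_{11}/F&=1+2k\coth\rho+k^2+k_\rho,\\
(\nabla^2F)_{22}/F&=1+k\tanh\rho+\frac{\psi_{ss}+\psi_s^2}{\cosh^2\rho},\\
(\nabla^2F)_{12}/F&=\frac{k_s+(\coth\rho-\tanh\rho+k)\psi_s}{\cosh\rho},\\
\frac{\abs{\nabla F}^2-1}{F^2}&=1+2k\coth\rho+k^2+\frac{\psi_s^2}{\cosh^2\rho}+\frac{1-e^{-2\psi}}{\sinh^2\rho}.
\end{align*}
By (\ref{eqn:krho}) and (\ref{eqn:slow}), the first, second and fourth quantities lie in $[\frac45,\,b^2+3b+2]$. The third has absolute value at most $\frac3{10}$, since $\coth\rho-\tanh\rho\leq1/\rho$. This proves the first assertion. If $\rho\geq R(s)+2$, then $k\leq1$ and $0\leq k_\rho\leq1$, which proves the second.
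\end{proof}

\subsection{Invariant $\calL$-harmonic functions}
A function on $M$ is called \emph{invariant} if it depends only on $(s,\rho)$. The function $G_0=G(o,\cdot)$ is an example.

\begin{thm}\label{thm:nonminimal}
For the metric (\ref{eqn:metric1}) and any $\lambda\geq0$, no invariant positive $\calL$-harmonic function on $M$ is minimal.
\end{thm}

Let $h$ be such a function, with $h(o)=1$. We first prove three lemmas. The constants $C$ below may depend on $n$ and $\lambda$. Note that $b$ changes by at most a factor $2$ on a ball of radius $2$. By Proposition \ref{prop:curv1} we have $\abs{\nabla\log h}\leq Cb$ on $M$, and $\abs{\nabla\log G_0}\leq Cb$ outside $B(o,1)$.

\begin{lemma}\label{lem:outside}
On $\set{\rho\geq3}$ we have $G_0\,h\,F^m\leq e^{Cb}$.
\end{lemma}

\begin{proof}
Let $\rho(x)\geq3$, and let $T$ be the set of points at distance less than $1$ from the orbit of $x$ under the rotations. Then $\abs{r-r_0}<1$ on $T$, where $r_0=r(x)\geq3$. Let $V=\int_TG(\cdot,y)\,dy$.

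We show that $V\leq4$. Take a smooth function $0\leq\eta\leq1$ that is supported in $[r_0-2,r_0+2]$ and equals $1$ on $[r_0-1,r_0+1]$. Let $\zeta\geq0$ solve $\zeta'+\zeta=\eta$ with $\zeta(0)=0$, and let $f=\int_r^\infty\zeta$. Then $0\leq f\leq4$. Since $\Delta r\geq(n-1)/\sqrt2\geq1$, we have $-\calL f\geq\zeta'+\zeta\Delta r\geq\eta(r)$. Hence $V\leq f\leq4$.

The function $V$ is $\calL$-harmonic outside $\overline T$. The maximum principle, applied to the Green potentials of $T$ on an exhaustion of $M$, gives $V\leq4h/\inf_Th$ everywhere. At the point $o$ this implies
\[
\vol(T)\cdot\inf_TG_0\cdot\inf_Th\leq4.
\]
By invariance and the Harnack inequality, the two infima are at least $e^{-Cb}G_0(x)$ and $e^{-Cb}h(x)$. Finally $\vol(T)\geq e^{-Cb}F(x)^m$, because $T$ contains the preimage of a unit disk of the half-plane, on which $\abs{\nabla\log F}\leq Cb$.
\end{proof}

Across the tube $\set{\rho\leq R}$ the Harnack inequality loses a factor $e^{CbR}$. The next lemma reduces the loss to $e^{Cb}$.

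\begin{lemma}\label{lem:inside}
Let $w=h$ or $w=G_0$. If $\abs t$ is large, then
\[
w(t,\rho)\leq e^{Cb(t)}\,w(t,R(t))\qquad\text{for }0\leq\rho\leq R(t).
\]
\end{lemma}

\begin{proof}
Write $b=b(t)$, $R=R(t)$, $\mu=b^{1/4}$ and $w_0=w(t,R+4)$. If $\abs t$ is large, then for $\abs{s-t}\leq b+1$ we have $s\neq0$, $b/2\leq b(s)\leq2b$ and $\abs{R(s)-R}\leq1$.

Consider a curve $\rho=R+4$, $\abs{s-t}\leq b$, with $\vartheta$ fixed. The curvature is at least $-10$ on the unit balls centered on it, and its length element is $\cosh(R+4)\,ds\leq Cb^{1/8}ds$. So $w(s,R+4)\leq w_0e^{\mu\abs{s-t}/2}$ when $\abs t$ is large. The Harnack inequality in the $\rho$-direction then gives
\[
w(s,\rho)\leq w_0\exp\left(\tfrac12\mu\abs{s-t}+Cb(R+4-\rho)\right)\qquad\text{for }\abs{s-t}\leq b,\ \rho\leq R+4.
\]
Let $Q=\set{\abs{s-t}\leq b,\ \rho\leq R-1}\subset M$. As $C(R+4)\leq\mu/2$ for large $\abs t$, we conclude that
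\begin{equation}\label{eqn:bdryQ}
w\leq e^{Cb}w_0\cosh\big(\mu(s-t)\big)\qquad\text{on }\pd Q.
\end{equation}

Now let
\[
v=\cosh\big(\mu(s-t)\big)\left(\frac{\cosh R}{\cosh\rho}\right)^{\mu^2}.
\]
On $Q$ we have $k=b(s)\tanh\rho$, so that
\[
\Delta v=v_{\rho\rho}+\big(\tanh\rho+m\coth\rho+mb(s)\tanh\rho\big)v_\rho+\frac{v_{ss}+m\psi_sv_s}{\cosh^2\rho}.
\]
By (\ref{eqn:slow}), for large $\abs t$,
\[
\frac{\Delta v}v\leq-(1+m)\mu^2+\mu^2\big(\mu^2-mb(s)\big)\tanh^2\rho+\mu^2+m\mu\leq0.
\]
The maximum principle and (\ref{eqn:bdryQ}) give $w\leq e^{Cb}w_0v$ on $Q$. At $s=t$ we have $v\leq e^{\mu^2R}\leq e^b$. The lemma follows from this and the Harnack inequality on the segment $s=t$, $R-1\leq\rho\leq R+4$.
\end{proof}

\begin{lemma}\label{lem:integral}
For any $\Lambda>0$, the function $W=e^{\Lambda b}/(1+F^2)$ satisfies $\int_MG_0Wh<\infty$.
\end{lemma}

\begin{proof}
The volume element is $F^m\cosh\rho\,d\rho\,ds\,d\vartheta$. Fix $s$ and put $F_*=F(s,R)$, so that $F_*\geq(e^R/2)^b$. For $\rho\geq R$ we have $F\geq F_*e^{\rho-R}$, and Lemma \ref{lem:outside} gives
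\[
\int_R^\infty\frac{G_0hF^m}{1+F^2}\cosh\rho\,d\rho\leq e^{Cb}F_*^{-2}.
\]
If $\abs s$ is large and $\rho\leq R$, then $G_0h\leq e^{Cb}F_*^{-m}$ by Lemmas \ref{lem:outside} and \ref{lem:inside}. Also $F^m/(1+F^2)\leq F_*^{m-1}$ there. Hence
\[
\int_0^R\frac{G_0hF^m}{1+F^2}\cosh\rho\,d\rho\leq e^{Cb}F_*^{-1}.
\]
Since $b\log b/\log\abs s\to20$, for large $\abs s$ we have
\[
e^{(C+\Lambda)b}F_*^{-1}\leq\exp\left((C+\Lambda+1)b-\tfrac18b\log b\right)\leq s^{-2}.
\]
The part of $M$ not covered by these estimates is bounded, and $G_0$ is locally integrable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonminimal}]
Let $\chi(\rho)$ be a smooth function that increases from $0$ to $1$ on $[\frac12,1]$. For a unit vector $e\in\Real^{n-1}$ put $\phi=\chi\,\langle\vartheta,e\rangle$. Then
\[
\calL(h\phi)=\langle\vartheta,e\rangle\left(h\Delta\chi+2\langle\nabla h,\nabla\chi\rangle-mF^{-2}\chi h\right).
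\]
We have $\abs{\Delta\chi}\leq Cb$, $F\geq\frac12$ on the support of $\chi$, and $F\leq e^{Cb}$ on $\set{\rho\leq2}$. So $\abs{\calL(h\phi)}\leq Wh$ if $\Lambda$ is large. By Lemma \ref{lem:integral} the Green potential
\[
P=\int_MG(\cdot,y)W(y)h(y)\,dy
\]
is finite at $o$. Hence it is finite everywhere and solves $-\calL P=Wh$.

Let $u_j$ be the $\calL$-harmonic function on $B(o,j)$ with boundary values $h\phi$. The maximum principle gives $\abs{u_j}\leq h$ and $\abs{u_j-h\phi}\leq P$. Moreover $u_j$ is odd under the reflection of $\Real^{n-1}$ in $e^\perp$, so $u_j(o)=0$. A subsequence converges to an $\calL$-harmonic function $u$ with the same three properties.

Suppose that $h$ is minimal. Then $h+u$ is a multiple of $h$, and $u(o)=0$ forces $u=0$. Thus $h\abs\phi\leq P$ for every $e$, that is, $h\leq P$ on $\set{\rho\geq1}$.

Next let $\rho(x)\leq1$ and $b=b(s(x))$. On $B(x,1)$ we have $Wh\geq e^{(\Lambda/2-C)b}h(x)$. By Laplacian comparison, $f=1-d(x,\cdot)^2$ satisfies $-\calL f\leq Cb$ on this ball. If $\Lambda$ was chosen large enough, the maximum principle gives $P\geq h(x)f$ on $B(x,1)$, and so $P(x)\geq h(x)$.

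Therefore $h\leq P$ on all of $M$. This is impossible, since a Green potential has no positive $\calL$-harmonic minorant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By Proposition \ref{prop:curv1}, the metric $g/2$ has $-4b(s)^2\leq K_M\leq-1$. Its distance function satisfies $\abs s\leq\sqrt2\,r$, so the curvature bounds of the theorem hold. The rescaling only changes $\lambda$ by a constant factor, so Theorem \ref{thm:nonminimal} remains valid.

Let $\xi$ be an end point of the axis. By Theorem \ref{thm:fibers}, the fiber $\Pi^{-1}(\xi)$ contains a minimal point $\omega$. The group $SO(n-1)$ acts by isometries fixing $o$ and $\xi$. So the orbit of $\omega$ is a connected set of minimal points in $\Pi^{-1}(\xi)$. By Theorem \ref{thm:nonminimal} the function $K(\cdot,\omega)$ is not invariant. Hence the orbit has more than one point, and it is uncountable.
\end{proof}

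\medskip

\section{Proof of Theorem \ref{thm:Poisson}}

In this section $\lambda=0$ and $n\geq4$. We first find a vector field on $\Hyp^2$ with two attracting strips, see Lemma \ref{lem:strips}. Then we realize a large multiple of it as the drift of a warped product.

\subsection{A vector field with two attracting strips}
Write the metric of $\Hyp^2$ as $g_0=dt^2+e^{2t}dx^2$ and put $\sigma=xe^t$. Then
\begin{gather*}
\abs{\nabla t}=1,\qquad\langle\nabla t,\nabla\sigma\rangle=\sigma,\qquad\abs{\nabla\sigma}^2=1+\sigma^2,\\
\nabla^2t=g_0-dt^2,\qquad\nabla^2\sigma=\sigma g_0.
\end{gather*}
Fix $\eta\in C_c^\infty(\Real)$ with $\eta(\sigma)=\sigma$ for $\abs\sigma\leq1$, and let $\psi=t+\eps\eta(\sigma)$. The function $\eta(\sigma)$ has bounded gradient and Hessian. So for all small $\eps>0$, on the whole plane,
\begin{equation}\label{eqn:psi}
\nabla^2\psi+d\psi^2\geq\tfrac12g_0,\qquad\langle\nabla t,\nabla\psi\rangle\geq\tfrac12.
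\end{equation}
With $f(\tau)=2+\cos\tau$ and a frequency $N\geq1$, define
\[
Y=2f(Nt)\nabla t+f(N\psi)\nabla\psi.
\]

\begin{lemma}\label{lem:strips}
There are $\eps,\delta\in(0,1)$, $N\geq1$, numbers $\alpha_1<\beta_1<\alpha_2<\beta_2$ in $(-\frac12,0)$ with $\beta_j-\alpha_j>4\delta$, and a smooth function $Z$ on $S=\set{\abs\sigma\leq\eps}$ with bounded gradient and Hessian, such that (\ref{eqn:psi}) holds, $\abs{Z-\sigma/\eps}\leq\frac1{10}$, and for $j=1,2$
\[
YZ\geq\delta\ \text{ where }\alpha_j\leq Z\leq\alpha_j+2\delta,\qquad YZ\leq-\delta\ \text{ where }\beta_j-2\delta\leq Z\leq\beta_j.
\]
\end{lemma}

\begin{proof}
We use the classical method of averaging. Let
\[
w(\tau,\phi)=\frac{f(\tau+\phi)}{2f(\tau)+f(\tau+\phi)},\qquad\bar w(\phi)=\frac1{2\pi}\int_0^{2\pi}w(\tau,\phi)\,d\tau.
\]
Since $w(\tau,0)=\frac13$ and $w(\tau,\pi)=8/(6+\cos\tau)-1$, we have
\[
\bar w(0)=\frac13<\bar w(\pi)=\frac8{\sqrt{35}}-1<\frac12.
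\]
Consider $\Theta(z)=z+\bar w(Lz)$ on the interval $(-\bar w(\pi),-\bar w(0))$. It is positive where $Lz$ is an odd multiple of $\pi$, and negative where $Lz$ is an even multiple of $\pi$. Fix $L\geq1$ so large that this interval contains points $\alpha_1<\beta_1<\alpha_2<\beta_2$ with $\Theta(\alpha_j)>0>\Theta(\beta_j)$. Then fix $\delta>0$ such that $\beta_j-\alpha_j>4\delta$, $\Theta\geq2\delta$ on $[\alpha_j,\alpha_j+2\delta]$, and $\Theta\leq-2\delta$ on $[\beta_j-2\delta,\beta_j]$.

Put $N=L/\eps^2$ and $z=\sigma/\eps$. On $S$ we have $\abs z\leq1$ and $N\psi=Nt+Lz$. A direct computation gives
\[
Yt=2f(Nt)+(1+\eps^2z)f(Nt+Lz)\geq2,\qquad Yz=z\,Yt+f(Nt+Lz).
\]
Hence $Yz/Yt=z+w(Nt,Lz)+O(\eps^2)$, uniformly on $S$. The function
\[
Q(\tau,\phi)=\int_0^\tau\big(w(\tau',\phi)-\bar w(\phi)\big)\,d\tau'
\]
is smooth and $2\pi$-periodic in both variables. Let $Z=z-N^{-1}Q(Nt,Lz)$. Then $Z=z+O(\eps^2)$, and
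\[
\frac{YZ}{Yt}=\big(1-\eps^2Q_\phi(Nt,Lz)\big)\frac{Yz}{Yt}-w(Nt,Lz)+\bar w(Lz)=\Theta(Z)+O(\eps^2).
\]
It remains to fix $\eps$ small enough.
\end{proof}

\subsection{The metric and the trapping estimate}
From now on the data of Lemma \ref{lem:strips} are fixed. For a large constant $a$ put
\[
b(t)=a\log(e+t^2),\qquad\Psi(t)=\int_0^tb(\tau)f(N\tau)\,d\tau.
\]
On $M=\Hyp^2\times\Real^{n-2}$, with base point $t=x=0$, $y=0$, consider the complete metric
\begin{equation}\label{eqn:metric2}
g=g_0+\sum_{i=1}^{n-2}F_i^2\,dy_i^2,\qquad F_1=\dots=F_{n-3}=e^{\frac2{n-3}\Psi(t)},\quad F_{n-2}=e^{\Psi(\psi)}.
\end{equation}

\begin{proposition}\label{prop:curv2}
If $a$ is large, then $-C\log^2(e+r^2)\leq K_M\leq-1$ for some constant $C$.
\end{proposition}

\begin{proof}
The eigenvalues of the curvature operator of (\ref{eqn:metric2}) are $-1$, the eigenvalues of $-\nabla^2F_i/F_i$, and the numbers $-\langle\nabla\log F_i,\nabla\log F_j\rangle$ with $i\neq j$. Each $F_i$ has the form $e^{c\Psi(\phi)}$, where $\phi$ is $t$ or $\psi$, and $c$ is $2/(n-3)$ or $1$. Thus
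\[
\nabla^2F_i/F_i=c\Psi'\,\nabla^2\phi+\big(c\Psi''+c^2\Psi'^2\big)\,d\phi^2.
\]
We have $a\leq b\leq\Psi'\leq3b$ and $\abs{\Psi''}\leq(N+3)b$. For large $a$ the coefficient of $d\phi^2$ is at least $c\Psi'$, and (\ref{eqn:psi}) gives $\nabla^2F_i/F_i\geq\frac12c\Psi'g_0\geq g_0$. It also gives $\langle\nabla\log F_i,\nabla\log F_j\rangle\geq1$. All these quantities are at most $Cb(t)^2$, and $\abs t\leq r$.
\end{proof}

On functions that do not depend on $y$, the Laplace operator of $M$ is
\begin{equation}\label{eqn:drift}
\Delta=\Delta_{\Hyp^2}+2b(t)f(Nt)\nabla t+b(\psi)f(N\psi)\nabla\psi.
\end{equation}
Since $b'$ and $\psi-t$ are bounded, the drift differs from $b(t)Y$ by a bounded vector field. Moreover
\begin{equation}\label{eqn:Deltat}
\Delta t\geq1+2b(t).
\end{equation}
For $j=1,2$ let $D_j\subset M$ be the set where $\abs\sigma<\eps$ and $\alpha_j<Z<\beta_j$. The two sets are disjoint, and $Z\in\set{\alpha_j,\beta_j}$ on $\pd D_j$. Let $C_j\subset D_j$ be the set where $Z=(\alpha_j+\beta_j)/2$. It contains points with any prescribed values of $t$ and $y$.

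\begin{lemma}\label{lem:barrier}
If $a$ is large, there are $T>0$ and bounded positive superharmonic functions $v_j$ on $D_j\cap\set{t>T}$, continuous up to the boundary, such that $v_j\geq1$ on the boundary and $v_j\to0$ as $t\to\infty$ in $C_j$.
\end{lemma}

\begin{proof}
Take a smooth function $\chi$ on $[\alpha_j,\beta_j]$ that is symmetric about the midpoint and has the following properties:
\begin{itemize}
\item $\chi(Z)=Z-\alpha_j$ on $[\alpha_j,\alpha_j+\delta]$;
\item $0\leq\chi'\leq1$ on $[\alpha_j,\alpha_j+2\delta]$;
\item $\chi$ is constant on $[\alpha_j+2\delta,\beta_j-2\delta]$.
\end{itemize}
At each point either $\abs{\chi'}=1$ or $\chi\geq\delta$. By Lemma \ref{lem:strips} we have $\chi'(Z)\,YZ\geq\delta\abs{\chi'(Z)}$.

Let $\kappa=\delta/(2\sup_S\abs{\nabla Z}^2)$. Fix $a\geq2/(\kappa\delta)$ large enough for Proposition \ref{prop:curv2}, and put $E=\exp(-\kappa b(t)\chi(Z))$. As $b'$ and $b''$ are bounded, formula (\ref{eqn:drift}) gives on $D_j$
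\[
\frac{\Delta E}E=\kappa^2b^2\chi'^2\abs{\nabla Z}^2-\kappa b^2\chi'\,YZ+O(b)\leq-\tfrac12\kappa\delta b^2\abs{\chi'}+Cb.
\]
Where $\abs{\chi'}=1$, this is negative for large $t$. Where $\chi\geq\delta$, we have $E\leq e^{-\kappa\delta b}\leq t^{-4}$. So $\Delta E\leq Cbt^{-4}$ for large $t$. On the other hand, (\ref{eqn:Deltat}) gives $\Delta(1/t)\leq-2bt^{-2}$ for $t\geq2$. Therefore $v_j=E+T/t$ has the required properties if $T$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Poisson}]
The curvature bounds follow from Proposition \ref{prop:curv2}. Let $X_\tau$ be Brownian motion on $M$ with generator $\Delta$. It does not explode, because $\Ric\geq-C(1+r^2)$. By \cite{Hs} it converges almost surely to a point $X_\infty\in S_\infty(M)$.

Let $\Omega_j$ be the event that $X_\tau\in D_j$ for all large $\tau$. The two events are disjoint and invariant under time shifts. So $u_j(q)=\mathbb P_q(\Omega_j)$ is harmonic, and $u_1+u_2\leq1$. By Lemma \ref{lem:barrier} and optional stopping, a path started at $q\in D_j\cap\set{t>T}$ leaves this set with probability at most $v_j(q)$. Hence
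\begin{equation}\label{eqn:limits}
u_j\to1\qquad\text{as }t\to\infty\text{ in }C_j.
\end{equation}
In particular $u_j>0$ on $M$. We show that $u=u_1$ has the stated properties.

For $y\in\Real^{n-2}$, the curve $t\mapsto(t,0,y)$ is a unit speed geodesic. Let $\xi(y)\in S_\infty(M)$ be its end point as $t\to\infty$.

\begin{claim}
The $y$-coordinate of $X_\tau$ converges almost surely to a limit $y_\infty$. Conditioned on $\Omega_j$, the law of $y_\infty$ is equivalent to Lebesgue measure, and $X_\infty=\xi(y_\infty)$.
\end{claim}

By (\ref{eqn:Deltat}) and It\^o's formula, $\liminf t(X_\tau)/\tau\geq1$ almost surely. The functions $F_i$ grow at least exponentially in $t$, so the integrals $\int_0^\infty F_i(X_\tau)^{-2}d\tau$ are finite. Given the projection of the path to $\Hyp^2$, the coordinates $y_i$ are independent Brownian motions run with the clocks $2\int_0^\tau F_i^{-2}$. So $y_\infty$ exists, and its conditional law is a non-degenerate Gaussian. The event $\Omega_j$ depends only on the projection, which proves the statement about the law.

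On $\Omega_j$ we have $\abs{\sigma(X_\tau)}\leq1$ for large $\tau$, so $X_\tau$ is within distance $1$ of the point $(t(X_\tau),0,y(X_\tau))$. The point at time $t\in[0,\infty]$ on a geodesic ray depends continuously in $\tilde M$ on $t$ and on the initial vector, see \cite{EO}. Hence $\xi(\cdot)$ is continuous and $X_\infty=\xi(y_\infty)$. This proves the claim.

Suppose that $u$ has the form (\ref{eqn:Poisson}). By martingale convergence, $u(X_\tau)$ tends almost surely both to $\varphi(X_\infty)$ and to the indicator function of $\Omega_1$. The claim for $\Omega_1$ then gives $\varphi(\xi(y))=1$ for almost every $y$. The claim for $\Omega_2$ gives $\varphi(\xi(y))=0$ for almost every $y$. This contradiction proves (1).

By the claim, the set $\xi(\Real^{n-2})$ has positive harmonic measure. For each $y$, both $C_1$ and $C_2$ contain sequences that tend to $\xi(y)$ within distance $1$ of the ray $t\mapsto(t,0,y)$. By (\ref{eqn:limits}), $u$ tends to $1$ along the first sequence and to $0$ along the second. This proves (2).
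\end{proof}

\medskip

\end{document}
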